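\documentclass{amsart}
\usepackage{amssymb}

\newcommand{\RR}{{\mathbb R}}
\newcommand{\TT}{{\mathbb T}}
\newcommand{\p}{\partial}
\newcommand{\dt}{\partial_t}
\newcommand{\na}{\nabla}
\newcommand{\G}{\Gamma}
\newcommand{\Om}{\Omega}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\lam}{\lambda}
\newcommand{\ep}{\varepsilon}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cB}{{\mathcal B}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\f}{\frac}
\DeclareMathOperator{\dv}{div}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\theoremstyle{remark}
\newtheorem{remark}{Remark}

\begin{document}

\title[Finite-time singularities for water waves]{Finite-time singularities for the water-waves problem with an emerging bottom or fixed contact points}
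\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that irrotational gravity water waves in two and three dimensions develop a singularity in finite time when the water covers the bottom, the bottom rises above the still water level, and the energy is below an explicit threshold. The surface is allowed to overturn. This gives, over a fixed smooth bottom, singularities from arbitrarily small smooth data. We also prove a depth-limited breaking law: a small wave ceases to be a smooth graph if linear theory places its trough below the edge of a flat reef. In a star-shaped basin this happens for every nonzero wave, once the reef is shallow enough. Finally, we show that a solution with fixed contact points which exists for all real times is at rest, provided that gravity is absent or the excess volume is nonnegative.
\end{abstract}

\maketitle
\tableofcontents

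\section{Introduction}

We consider an ideal fluid of unit density above a fixed periodic bottom
\[
\G_b=\{(x,z)\,|\,z=b(x),\ x\in\TT^d\},\qquad d=1,2,\quad b\in C^\infty(\TT^d).
\]
At time $t$ the fluid fills a bounded domain $\Om=\Om(t)\subset\{z>b(x)\}$, whose boundary consists of $\G_b$ and a free surface $\G_t$. The velocity $v=(u,w)=\na\Phi$ has a periodic potential, and $w$ is its vertical component. The gravity $g$ is positive, except in Section \ref{contact}, and there is no surface tension. Euler's equation takes Bernoulli's form
\begin{equation}\label{Bernoulli}
\Delta\Phi=0,\qquad \dt\Phi+\tfrac12|v|^2+gz+P=0\qquad\hbox{in}\quad\Om,
\end{equation}
where $P$ is the pressure. The boundary conditions are
\begin{equation}\label{bc}
v\cdot n_b|_{\G_b}=0,\qquad P|_{\G_t}=0,\qquad \G_t\ \hbox{moves with the velocity}\ v.
\end{equation}

\begin{definition}\label{smooth}
A solution of \eqref{Bernoulli}--\eqref{bc} is \emph{smooth} on $[0,T]$ if the $\G_t$ form a $C^2$ family of compact embedded hypersurfaces of $\{z>b(x)\}$, and $\Phi$ is $C^2$ in $(t,x,z)$ up to the boundary. It is a \emph{graph solution} if in addition $\G_t=\{z=\zeta(t,x)\}$ with $\zeta\in C^2$.
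\end{definition}

Let us first recall some earlier works. When $\G_t\cap\G_b=\emptyset$, the problem is locally well-posed under Taylor's sign condition $-\na_{n_t}P>0$, see \cite{Wu1,Wu2,Lannes,ABZ}. Small localized waves on deep water are global \cite{Wu3,GMS,AD,IP}.

The theory is more recent when the surface meets the bottom. For gravity waves with small contact angles, de Poyferr\'e \cite{Poyferre} proves a priori estimates. Ming and Wang \cite{MW1,MW2} prove local well-posedness with surface tension, and Lannes and M\'etivier \cite{LM} treat shallow-water models. Our starting point is the paper of Ming \cite{Ming}, which proves a weighted a priori estimate without gravity, for solutions whose contact points remain fixed during a short time.

As for singularities, Castro, C\'ordoba, Fefferman, Gancedo and L\'opez-Fern\'andez \cite{CCFGL} construct waves which turn over. Splash singularities are constructed in \cite{CCFGG,CS}. These solutions are obtained from the local theory, near a configuration which is already vertical or self-touching. Singularities for surfaces with an angled crest are found in \cite{CEG}, and we refer to \cite{LY} for flows with vorticity. Coutand \cite{Coutand} proves a singularity for a heavy drop falling in a lighter fluid, with surface tension and symmetry. His proof uses a differential inequality for the velocity on the wall, and it is the closest precedent of our method. It is also known that a regular surface cannot reach the bottom in finite time, see \cite{GG}.

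\subsection{Main result of the paper}
The works on contact points concern short times. We ask what happens later, in three situations: the bottom is about to emerge, a wave meets very shallow water, or the contact points are fixed. In each case we prove that the solution breaks down.

Let $M=|\Om|$. The \emph{still water level} $z_*$ is the number such that $\Om_*=\{b(x)<z<z_*\}$ has volume $M$. We set
\[
\delta=\max b-z_*,\qquad K=\f12\int_\Om|v|^2,\qquad U=g\int_\Om z-g\int_{\Om_*}z,\qquad \cE=K+U.
\]
Then $U\ge0$, and $M$, $\delta$, $\cE$ are conserved. The condition $\delta>0$ means that the same volume of water would leave an island dry at rest.

\begin{theorem}\label{main}
Let $\bar b$ be the mean of $b$, and assume that
\begin{equation}\label{criterion}
\mu:=gM\delta-|b-\bar b|_{L^2}\sqrt{2g\cE}-\big(7+|\na b|_{L^\infty}\big)\cE>0.
\end{equation}
If the solution is smooth on $[0,T]$, then $T\le C\mu^{-2}$. The constant $C$ depends only on $b$, $g$ and an upper bound for the oscillations of $z$ and $\Phi$ over $\Om(0)$.
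\end{theorem}

No bound on the slope or the curvature is assumed, and overturning is allowed. Thus the flow really becomes singular: it loses regularity, or the boundary of the fluid touches itself. Like the criterion of Sideris \cite{Sideris} for compressible fluids, \eqref{criterion} involves only integrals of the data. It can be satisfied over every non-flat bottom. Indeed, fix $z_1\in(\min b,\max b)$ and release the water from rest under any smooth graph $\zeta>b$ which is uniformly close enough to $\max\{b,z_1\}$.

The proof also applies to small data with a general profile. For a graph solution we write $\psi=\Phi|_{z=\zeta}$.

\begin{corollary}\label{small}
Let $\max b=0$, and let the set $\{b<0\}$ be nonempty and connected. Let $\eta_0,\psi_0\in C^\infty(\TT^d)$ satisfy
\[
\int\eta_0\,dx<0,\qquad \eta_0>0\quad\hbox{on}\quad\{b=0\}.
\]
Then there is $C$ such that, for all small $\ep>0$, no smooth solution with $(\zeta,\psi)|_{t=0}=\ep(\eta_0,\psi_0)$ exists on $[0,C\ep^{-2}]$.
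\end{corollary}

Here the bottom is fixed and the data tend to zero in $C^\infty$. The depth is positive for each $\ep$, but its minimum tends to zero with $\ep$. So there is no conflict with the small-data theory around a rest state of positive depth.

\begin{remark}
These solutions do exist for a short time. If $v(0)=0$, then $P(0)$ is harmonic, and it is positive by Lemma \ref{Q lemma} below. Hopf's lemma gives Taylor's sign condition. The main theorem of \cite{ABZ} then provides a unique local solution in Sobolev spaces of any large order, for these data and all nearby ones.
\end{remark}

In our second result the rest state has positive depth everywhere, and the third one concerns the setting of \cite{Ming}. The exact statements are given in Sections \ref{reef} and \ref{contact}.

\begin{theorem}(Informal version of Theorems \ref{breaking} and \ref{fixed})

(1) Let a basin be surrounded by a flat reef, and consider a wave of small amplitude $\ep$. If linear theory predicts a trough below the edge of the reef before time $T$, then there is no graph solution on $[0,T]$. In a star-shaped basin this applies to every nonzero linear wave, when the depth on the reef is a small enough multiple of $\ep$.

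(2) Let $d=1$, let the contact points be at rest, and assume that $g=0$ or that the excess volume is nonnegative. Then a solution which exists for all $t\in\RR$ is at rest.
\end{theorem}

The proof of Theorem \ref{main} comes from two observations. The first one is that $\dt\Phi\le-gz$ throughout the fluid. On the top of the bottom this bound holds however thin the film of water is, and it spreads along $\G_b$ because $\int|v|^2$ over $\G_b$ is controlled by an exact identity. In the bulk, on the other hand, $\Phi$ changes at a rate close to $-gz_*$, which is larger than $-g\max b$. The second observation is that water whose potential is far above that of the bottom receives almost no support from the bottom. Such water would fall freely, so its volume must be small.

The difficulty is to use the second observation with no information on the shape of $\Om$, where we have neither a trace inequality nor a Poincar\'e inequality. We localize with functions of $\Phi$ itself. The pressure then cancels in the balance of vertical momentum. The remaining cubic term is bounded by a Morawetz-type estimate which needs no smallness.

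\begin{remark}
Our proofs do not identify the type of the singularity, and the bounds on the lifespan are not claimed to be sharp. Theorem \ref{breaking} leaves open that the wave overturns and remains smooth for a while. Theorem \ref{fixed} is a nonexistence result, and we do not prove local existence with contact points.
\end{remark}

\subsection{Organization of the paper}
Section \ref{preliminaries} contains some identities and lower bounds for the pressure. Theorem \ref{main} and Corollary \ref{small} are proved in Section \ref{potential}. Section \ref{reef} deals with the reef, and Section \ref{contact} with fixed contact points.

\subsection{Notations}
- $n_t$, $n_b$ are the outward unit normals on $\G_t$, $\G_b$, and $e_z$ is the upward unit vector.\\
- $D_t=\dt+v\cdot\na$.\\
- $\Phi_b$, $v_b$, $P_b$ are the values at $z=b(x)$, seen as functions of $(t,x)$. One has $|\na\Phi_b|\le(1+|\na b|)|v_b|$.\\
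- $L=\f12|v|^2-gz$ and $Q=P+\f12|v|^2$.\\
- $|\cdot|_{L^p}$, $|\cdot|_{H^s}$ are norms of functions of $x$, and $\|\cdot\|$ is used for functions of $(x,z)$.\\
- An integral in $dx$ is taken over all values of $x$ unless a set is indicated.

\section{Preliminaries}\label{preliminaries}

For a $C^1$ function $F$ one has $\f d{dt}\int_\Om F=\int_\Om D_tF$, and \eqref{Bernoulli} gives
\begin{equation}\label{material}
D_tv=-\na P-ge_z,\qquad D_t\Phi=L-P,\qquad D_tL=-v\cdot\na P-2gw.
\end{equation}
In particular, if $V(x,z)$ is smooth, divergence free and zero on $\G_b$, then
\begin{equation}\label{momentum}
\f d{dt}\int_\Om v\cdot V=\int_\Om(v\cdot\na V)\cdot v-g\int_\Om V\cdot e_z.
\end{equation}

\begin{lemma}\label{identities}
For $f\in C^1(\RR)$ there hold
\begin{align}
\f d{dt}\int_\Om f(\Phi)&=\int_\Om f'(\Phi)(L-P),\label{id1}\\
\f d{dt}\int_\Om f(\Phi)w&=\int_\Om f'(\Phi)Lw-g\int_\Om f(\Phi)+\int f(\Phi_b)P_b\,dx,\label{id2}\\
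\f d{dt}\int_\Om f(\Phi)L&=\int_\Om f'(\Phi)\Big[L^2+P\big(\tfrac12|v|^2+gz\big)\Big]-2g\int_\Om f(\Phi)w.\label{id3}
\end{align}
Moreover,
\begin{equation}\label{id4}
\f d{dt}\Big(\int\Phi_b\,dx+\int_\Om w\Big)=-\f12\int|v_b|^2dx-g\Big(M+\int b\,dx\Big).
\end{equation}
\end{lemma}

\begin{proof}
By \eqref{bc}, integration by parts gives
\[
-\int_\Om f(\Phi)\p_zP=\int_\Om f'(\Phi)wP+\int f(\Phi_b)P_b\,dx,\qquad
-\int_\Om f(\Phi)v\cdot\na P=\int_\Om f'(\Phi)|v|^2P.
\]
Together with \eqref{material} this proves \eqref{id1}--\eqref{id3}. For \eqref{id4}, add \eqref{id2} with $f=1$ to the integral of $\dt\Phi_b=-\f12|v_b|^2-gb-P_b$.
\end{proof}

Identity \eqref{id4} is a form of one of the conservation laws of Benjamin and Olver \cite{BO}; see also \cite{Coutand}.

Over a curved bottom the pressure may be negative. The next two lemmas replace its positivity.

\begin{lemma}\label{Q lemma}
One has $Q\ge0$, that is $\dt\Phi\le-gz$, in $\overline\Om$.
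\end{lemma}

\begin{proof}
The function $Q=-\dt\Phi-gz$ is harmonic, and $\na_{n_b}Q=-g\,n_b\cdot e_z>0$ on $\G_b$. Hence its minimum is attained on $\G_t$, where $Q=\f12|v|^2$.
\end{proof}

\begin{lemma}\label{P lemma}
There are $\tau,C>0$ depending only on $b$ such that
\[
P\ge-CK\quad\hbox{in}\ \ \Om\cap\{z-b\ge\tau\},\qquad P\ge-\tfrac14|v|^2-CK\quad\hbox{in}\ \ \Om.
\]
\end{lemma}

\begin{proof}
{\bf Step 1.} Away from the bottom. We have $\Delta P=-|\na v|^2$ and $P|_{\G_t}=0$. So $P_-=\max\{-P,0\}$, extended by zero, is subharmonic in the whole region $\{z>b\}$. Lemma \ref{Q lemma} gives $P_-\le\f12|v|^2$, hence $\int P_-\le K$. The mean value inequality proves the first bound, for any fixed $\tau$.

{\bf Step 2.} Near the bottom. Since $\na v$ is symmetric and $v$ is tangent to $\G_b$, there is $A_1=A_1(b)$ such that
\[
\na_{n_b}|v|^2=-2v\cdot\na_vn_b\le A_1|v|^2\qquad\hbox{on}\quad\G_b.
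\]
Let $s=z-b(x)$ and $h=1-A_1s-A_2s^2$, where $A_2=A_1|\Delta b|_{L^\infty}$. Then
\[
\Delta h=(A_1+2A_2s)\Delta b-2A_2|\na s|^2.
\]
So for small $\tau$ we have $\Delta h\le0$ and $\f12\le h\le1$ when $0\le s\le\tau$. The components $v_i$ of $v$ are harmonic, so in this layer
\[
\Delta\f{|v|^2}h=\f2h\sum_i\Big|\na v_i-v_i\f{\na h}h\Big|^2-\f{|v|^2\Delta h}{h^2}\ge0.
\]
Thus $S=|v|^2/h-4Q$ is subharmonic in $\Om\cap\{s<\tau\}$. On $\G_b$ one has $h=1$ and $\na_{n_b}h\ge A_1$, so $\na_{n_b}S<0$, and $S$ has no maximum there. On the rest of the boundary,
\[
S\le2|v|^2-4Q=-4P\le CK
\]
by Step 1 and \eqref{bc}. Therefore $|v|^2\le4Q+CK$ in the layer, which is the second bound.
\end{proof}

\section{Weighted estimates for the potential and formation of singularities}\label{potential}

In this section $\delta>0$. We choose the origin of $z$ and the additive constant in $\Phi$ so that
\[
\max b=0,\qquad z_*=-\delta,\qquad \max\Phi(0,\cdot)=0.
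\]
We set
\[
\beta=|b|_{L^\infty},\qquad e=\tfrac12|v|^2+g(z+\beta)\ge0.
\]
Note that $M\le|b|_{L^1}$ and $\int_\Om e\le\cE+g\beta M$. In Propositions \ref{Morawetz} and \ref{upper} the constants depend only on $b$, $g$ and an upper bound for $\cE$.

\subsection{A Morawetz-type estimate}

\begin{proposition}\label{Morawetz}
Let $f\in C^1(\RR)$ satisfy $0\le f\le1$ and $0\le f'\le2$. Then a smooth solution on $[0,T]$ satisfies
\[
\int_0^T\!\!\int_\Om f'(\Phi)L^2\le C(1+T).
\]
\end{proposition}

\begin{proof}
Subtracting $g\beta$ times \eqref{id1} from \eqref{id3}, we get
\begin{equation}\label{shifted}
\f d{dt}\int_\Om f(\Phi)(L-g\beta)=\int_\Om f'(\Phi)\big[L(L-g\beta)+Pe\big]-2g\int_\Om f(\Phi)w.
\end{equation}
We claim that
\[
L(L-g\beta)+Pe\ge\tfrac14L^2-C(1+e).
\]
Where $z-b\ge\tau$, this follows from the first bound of Lemma \ref{P lemma}. Where $z-b<\tau$, the height $z$ is bounded. Writing $k=\f12|v|^2$ and using the second bound, we have there
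\[
L(L-g\beta)\ge k^2-C(1+k),\qquad Pe\ge-\tfrac12k^2-C(1+k),\qquad L^2\le2k^2+C.
\]
The claim follows. We now integrate \eqref{shifted} in time, and use $|L-g\beta|\le e$ and $\int_\Om(1+e)\le C$.
\end{proof}

\subsection{An upper bound for the potential}

\begin{proposition}\label{upper}
A smooth solution on $[0,T]$ with $T\ge1$ satisfies
\[
\int_{\Om(T)}\Phi\le3\cE T+C\sqrt T.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} The potential on the bottom. Let $N(t)$ be the measure of the set $\{x\,|\,\Phi_b(t,x)>\sqrt T\}$. We prove that
\begin{equation}\label{N bound}
\int_0^TN(t)\,dt\le C\sqrt T.
\end{equation}
Set $X(t)=\int_0^t\int|v_b|^2dx\,dt'$. We have no a priori bound for $X$, so we estimate $N$ in two ways.

Let $b(x_0)=0$, so that $|b(x)|\le C|x-x_0|^2$. Lemma \ref{Q lemma} gives $\Phi_b\le g|b|T$. Hence $(\Phi_b-\f12\sqrt T)_+$ vanishes on the ball of center $x_0$ and radius $r=cT^{-1/4}$. A function $F$ on $\TT^d$ which vanishes on such a ball satisfies $|F|_{L^2}^2\le Cr^{-d}|\na F|_{L^2}^2$, by Poincar\'e's inequality. Since $d\le2$, we obtain
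\[
N\le Cr^{-d}T^{-1}X'\le CT^{-1/2}X'.
\]
On the other hand, \eqref{id4} gives
\[
\int\Phi_b\,dx\le C_1T-\tfrac12X
\]
with some $C_1\ge1$. If $X(t)\ge4C_1T$, the mean of $\Phi_b$ is therefore at most $-cX$, and Poincar\'e's inequality gives $N\le CX'/X^2$. We use the first estimate as long as $X\le4C_1T$, and the second one afterwards. Their integrals are at most $C\sqrt T$ and $C/T$, which proves \eqref{N bound}.

{\bf Step 2.} The volume of water with large potential. Choose a smooth $f$ with
\[
f=0\ \hbox{ on }(-\infty,\sqrt T],\qquad f=1\ \hbox{ on }[2\sqrt T,\infty),\qquad 0\le f'\le2/\sqrt T,
\]
and let $F(s)=\int_{-\infty}^sf$. On the bottom $P_b\le-\dt\Phi_b+g\beta$. Since $F\ge0$ and $F(\Phi)=0$ at $t=0$, \eqref{N bound} gives
\[
\int_0^T\!\!\int f(\Phi_b)P_b\,dx\,dt\le-\int F(\Phi_b(T))\,dx+g\beta\int_0^TN\,dt\le C\sqrt T.
\]
By Proposition \ref{Morawetz} and the Cauchy--Schwarz inequality,
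\[
\int_0^T\!\!\int_\Om f'(\Phi)|Lw|\le(CT)^{1/2}\big(4\cE\sqrt T\big)^{1/2}.
\]
Since $\int_\Om|w|\le C$, integrating \eqref{id2} yields
\begin{equation}\label{volume}
\int_0^T\!\!\int_\Om f(\Phi)\le C\sqrt T+C\sqrt\cE\,T^{3/4}.
\end{equation}

{\bf Step 3.} End of the proof. By Lemma \ref{Q lemma},
\[
L-P=|v|^2-Q-gz\le|v|^2+g\beta.
\]
We apply \eqref{id1} to $F$ and use \eqref{volume}:
\[
\int_{\Om(T)}F(\Phi)\le2\cE T+C\sqrt T+C\sqrt\cE\,T^{3/4}\le3\cE T+C\sqrt T.
\]
Since $\Phi\le F(\Phi)+2\sqrt T$, the proposition follows.
\end{proof}

\subsection{Formation of singularities}
The opposite bound comes from a virial identity, of the kind used in \cite{AZ} for the equipartition of energy.

\begin{proof}[Proof of Theorem \ref{main}]
Condition \eqref{criterion} implies $\delta>0$, and it bounds $\cE$ and $\mu$ in terms of $b$ and $g$. So we may assume $T\ge1$. Let
\[
I(t)=\int_\Om\big(\Phi+(z-b)w\big).
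\]
Since $-\int_\Om(z-b)\p_zP=\int_\Om P$, the pressure cancels in $I'$, and \eqref{material} gives
\[
I'=\int_\Om\big(\tfrac12|v|^2+w^2-w\,u\cdot\na b\big)-g\int_\Om(2z-b).
\]
The first integral is at least $-|\na b|_{L^\infty}K$. For the second one, set
\[
\sigma=1_\Om-1_{\Om_*},\qquad \xi(t,x)=\int\sigma\,dz.
\]
Then $\int\xi\,dx=0$, and $\sigma$ has the sign of $z-z_*$. Therefore
\begin{equation}\label{U bound}
U=g\iint|\sigma|\,|z-z_*|\,dz\,dx\ge\f g2|\xi|_{L^2}^2.
\end{equation}
Direct integration gives $\int_{\Om_*}(2z-b)=z_*M=-\delta M$. Hence
\[
-g\int_\Om(2z-b)=gM\delta-2U+g\int b\,\xi\,dx,
\]
and
\begin{equation}\label{I lower}
I'\ge gM\delta+g\int b\,\xi\,dx-\big(2+|\na b|_{L^\infty}\big)\cE.
\end{equation}
By \eqref{U bound}, $g\int b\,\xi\,dx\ge-|b-\bar b|_{L^2}\sqrt{2g\cE}$. So $I'\ge\mu+5\cE$.

Next, $\f d{dt}\|z\|_{L^2(\Om)}\le\|w\|_{L^2(\Om)}\le\sqrt{2\cE}$. It follows that $\int_{\Om(T)}(z-b)w\le2\cE T+C$. Together with Proposition \ref{upper} and $|I(0)|\le C$, this gives
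\begin{equation}\label{I upper}
I(T)-I(0)\le5\cE T+C\sqrt T.
\end{equation}
Consequently $\mu T\le C\sqrt T$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{small}]
For small $\ep$ one has $\ep\eta_0>b$ and $c\le M<|b|_{L^1}$. The definition of $z_*$ gives
\[
\int\min\{-b,\delta\}\,dx=\ep\Big|\int\eta_0\,dx\Big|,
\]
so $c\ep\le\delta\le C\ep$. At $t=0$ the function $\sigma$ is supported in $|z-z_*|\le C\ep$, so $U(0)\le C\ep^2$. Dirichlet's principle gives $K(0)\le C\ep^2$, and the maximum principle bounds the oscillation of $\Phi(0)$. Thus $\cE\le C\ep^2$, $|\xi|_{L^2}\le C\ep$, and \eqref{I lower}, \eqref{I upper} hold uniformly in $\ep$.

Let $O=\{b<0\}$, and let $b_O<0$ be the mean of $b$ over $O$. Since $O$ is connected, the divergences of fields in $C_c^\infty(O)$ are dense among the functions of mean zero in $L^2(O)$. Given $\nu>0$, choose such a field $G$ with
\[
|b-b_O-\dv G|_{L^2(O)}\le\nu.
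\]
Outside $O$ one has $\xi\ge0$, so $\int_O\xi\,dx\le0$. Therefore
\[
\int(b-\dv G)\,\xi\,dx\ge b_O\int_O\xi\,dx-\nu|\xi|_{L^2}\ge-C\nu\ep.
\]
We fix $\nu$, independent of $\ep$, so that $C\nu\ep\le\f12M\delta$.

Take $a>0$ with $b<-2a$ on the support of $G$. Let $\vartheta(z)$ be smooth, equal to $0$ for $z\le-2a$ and to $1$ for $z\ge-a$. The field $V=(-\vartheta'G,\vartheta\dv G)$ is admissible in \eqref{momentum}, and $\int_{\Om_*}V\cdot e_z=0$. For small $\ep$ we have $|\vartheta(z)-1|\le C|z-z_*|$. So \eqref{momentum} and \eqref{U bound} give
\[
\f d{dt}\int_\Om v\cdot V\ge-g\int\xi\dv G\,dx-C\cE.
\]
We add this to \eqref{I lower}, integrate, and use \eqref{I upper}. For $T\ge1$ we find
\[
\big(\tfrac12gM\delta-C\ep^2\big)T\le C\sqrt T.
\]
Hence $T\le C\ep^{-2}$ for small $\ep$.
\end{proof}

\section{Depth-limited breaking on a reef}\label{reef}

\subsection{Linear waves and the breaking criterion}
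Let $O$ be a smooth connected open set whose closure lies inside a period cell. Let $H\in C^\infty(\overline O)$ be positive in $O$, with $H=0$ and $\na H\ne0$ on $\p O$. We extend $H$ by zero. The basin is the Lipschitz domain
\[
\cB=\{(x,z)\,|\,x\in O,\ -H(x)<z<0\}.
\]
The reef is the complement of $O$, and its edge is $\p O$. We use the following theorem of Jerison and Kenig \cite{JK1,JK2}, valid in bounded Lipschitz domains with connected boundary.

\begin{lemma}\label{JK}
Let $F\in H^1(\cB)$ be harmonic, with $\na_nF\in L^2(\p\cB)$. Then $\na F$ has nontangential limits almost everywhere, its nontangential maximal function is in $L^2(\p\cB)$, the trace of $F$ is in $H^1(\p\cB)$, and
\[
|\na F|_{L^2(\p\cB)}+\|\na F\|_{H^{1/2}(\cB)}\le C|\na_nF|_{L^2(\p\cB)}.
\]
\end{lemma}

Let $\varphi_j$ be the sloshing modes of $\cB$. They are harmonic, satisfy the Neumann condition on $z=-H$, and satisfy $\p_z\varphi_j=\lam_j\varphi_j$ on $z=0$, where $0<\lam_1\le\lam_2\le\cdots\to\infty$. Their traces $e_j=\varphi_j(\cdot,0)$ form an orthonormal basis of the functions of mean zero in $L^2(O)$, and $\int_\cB\na\varphi_j\cdot\na\varphi_k=\lam_j\delta_{jk}$. With $\omega_j=\sqrt{g\lam_j}$, a \emph{linear wave} is a pair
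\[
\eta=\sum_ja_j(t)e_j,\quad\varphi=\sum_j\f{a_j'(t)}{\lam_j}\varphi_j,\qquad a_j=\mathrm{Re}\,(c_je^{i\omega_jt}),\quad\sum_j\lam_j|c_j|^2<\infty.
\]
By the trace theorem and Lemma \ref{JK}, $\eta$ and $\na\varphi$ are bounded in $H^{1/2}$. Hence
\begin{equation}\label{L3}
\sup_t\big(|\eta|_{L^3(O)}+\|\na\varphi\|_{L^3(\cB)}\big)<\infty.
\end{equation}
If $\theta\in C_c^\infty(\RR)$, Lemma \ref{JK} also shows that $\int\theta\eta\,dt$ belongs to $H^1(O)$. So it has a trace on $\p O$.

\begin{definition}\label{trough}
The wave \emph{falls below $-\kappa$ at the edge before time $T$} if there is $\theta\in C_c^\infty(0,T)$, with $\theta\ge0$ and $\int\theta=1$, such that $\int\theta\eta\,dt<-\kappa$ on a subset of $\p O$ of positive measure. For $d=1$ we use the counting measure on $\p O$.
\end{definition}

From now on $v$, $\na\varphi$ and $\eta$ are extended by zero outside $\Om$, $\cB$ and $O$.

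\begin{assumption}\label{reef assumption}
The smooth bottom and the initial data satisfy
\begin{gather*}
|\na b|\le A,\qquad|b+H|\le A\ep^{3/4},\qquad b\ge-\kappa\ep\quad\hbox{on}\quad\p O,\\
|\zeta(0)-\ep\eta(0)|_{L^2}+\|v(0)-\ep\na\varphi(0)\|_{L^2}\le A\ep^{1+\ga}.
\end{gather*}
\end{assumption}

\begin{theorem}\label{breaking}
Let $A,\ga,\kappa,T>0$, and let $(\eta,\varphi)$ be a linear wave which falls below $-\kappa$ at the edge before time $T$. Then there is $\ep_0>0$ such that, for $0<\ep<\ep_0$, no graph solution on $[0,T]$ satisfies Assumption \ref{reef assumption}.
\end{theorem}

\begin{corollary}\label{every}
Assume that $H-(x-x_0)\cdot\na H\ge0$ in $O$ for some $x_0$, which holds if $\cB$ is convex. Then for every nonzero linear wave there are $\kappa,T>0$ to which Theorem \ref{breaking} applies.
\end{corollary}

\begin{remark}
(1) An admissible bottom is $b=-h_0-H\chi(\ep^{-3/4}H)$. Here $0<h_0\le\kappa\ep$ is the depth on the reef, and $\chi$ is a smooth cut-off which vanishes near $0$ and equals $1$ on $[1,\infty)$. Admissible data are $\zeta(0)=\ep\eta_0$, $v(0)=0$, for any $\eta_0\in C_c^\infty(O)$ of mean zero. Indeed, Bessel's inequality gives $\sum\lam_j(\eta_0,e_j)^2\le\|\na\eta_0\|^2_{L^2(\cB)}$.

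(2) For a single mode, the theorem says that a small wave breaks when the ratio of its height to the depth, both taken at the edge, is a fixed number larger than $2$. This has the form of the rule used in coastal engineering, which goes back to McCowan \cite{McCowan} and has the constant $0.78$. We do not expect the constant $2$ to be optimal.
\end{remark}

In Sections \ref{linear} and \ref{bottom} we consider a graph solution on $[0,T]$ which satisfies Assumption \ref{reef assumption}, with $\ep$ small. The constants may depend on $H$, $g$, the linear wave, $A$, $\ga$, $\kappa$ and $T$. They do not depend on $\ep$, $b$ or the solution. By conservation of energy,
\[
|\zeta|_{L^2}+\|v\|_{L^2}\le C\ep.
\]

\subsection{The linear approximation in the energy norm}\label{linear}

\begin{proposition}\label{approx}
Let $\ga'=\f12\min\{\ga,\f1{200}\}$. Then on $[0,T]$,
\[
|\zeta-\ep\eta|_{L^2}+\|v-\ep\na\varphi\|_{L^2}\le C\ep^{1+\ga'}.
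\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Test functions. Let $N\ge1$ and
\[
F=\sum_{\lam_j\le N}y_j\varphi_j,\qquad\sum y_j^2=1,\qquad f=\p_zF(\cdot,0).
\]
By Lemma \ref{JK} and the trace theorem, $\|F\|_{H^{3/2}(\cB)}+|f|_{H^{1/2}(O)}\le CN^{3/2}$. For small $\ell$ we construct a smooth function $F_\ell$ and a smooth divergence-free field $V_\ell$ on $\TT^d\times\RR$ with three properties. First, $V_\ell=0$ where $z+H\le c\ell$. Second, both have $W^{1,\infty}$ norm at most $CN^{3/2}\ell^{-3}$. Third, the four quantities
\begin{gather*}
\|\na F_\ell-\na F\|_{L^2(\cB)},\qquad|F_\ell(\cdot,0)-1_OF(\cdot,0)|_{L^2},\\
\|V_\ell-\na F\|_{L^2(\cB)},\qquad|V_\ell(\cdot,0)\cdot e_z-1_Of|_{L^2}
\end{gather*}
are at most $CN^{3/2}\ell^{1/4}$.

To obtain $F_\ell$, extend $F$ in $H^{3/2}$ and mollify at scale $\ell$. Then multiply by a cut-off in $x$ which equals $1$ on $O$ and is supported in its $\ell$-neighborhood. The part of the trace outside $O$ is estimated by its $L^4$ norm.

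To obtain $V_\ell$, let $V=\na F$ in $\cB$, $V=fe_z$ in $O\times(0,\infty)$, and $V=0$ elsewhere. This field is divergence free. Extension by zero is bounded in $H^{1/4}$, so $1_Of$, and $V$ on bounded slabs, have $H^{1/4}$ norm at most $CN^{3/2}$. Let $S_\ell$ be the flow at time $\ell$ of a smooth field of the form $(Y(x),-z)$ with $Y=\na H$ on $\overline O$. Set
\[
\widetilde V=\Big(\f{DS_\ell\,V}{\det DS_\ell}\Big)\circ S_\ell^{-1}.
\]
This field is again divergence free, and it has the form $\tilde f(x)e_z$ for $z>0$. By interpolation between $L^2$ and $H^1$, the $L^2$ norms of $\tilde f-1_Of$, and of $\widetilde V-V$ on bounded slabs, are at most $CN^{3/2}\ell^{1/4}$.

On $\overline O$ one has $|\na H|^2+H\ge c_0>0$. So along the flow both $H$ and $z+H$ satisfy $y'\ge c_0-y$, and they are at least $c_0\ell/2$ on the support of $\widetilde V$. We define $V_\ell$ by mollifying $\widetilde V$ at a small multiple of the scale $\ell$, with a kernel supported in $\{z<0\}$. Then $V_\ell(\cdot,0)\cdot e_z$ is a horizontal mollification of $\tilde f$, and the three properties follow.

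{\bf Step 2.} Equations for the low modes. Take $\ell=\ep^{1/10}$, so that $V_\ell$ vanishes on and below $\G_b$. Its flux through each horizontal plane is zero. Taylor's formula in $z$ therefore gives
\begin{align*}
\int_\Om V_\ell\cdot e_z&=\int\zeta\,V_\ell(\cdot,0)\cdot e_z\,dx+O(N^{3/2}\ell^{-3}\ep^2),\\
\int_\Om F_\ell&=\hbox{const}+\int\zeta\,F_\ell(\cdot,0)\,dx+O(N^{3/2}\ell^{-3}\ep^2).
\end{align*}
Also $|\Om\setminus\cB|\le C\ep^{3/4}$, so $\int_{\Om\setminus\cB}|v|\le C\ep^{11/8}$. We insert these bounds in $\f d{dt}\int_\Om F_\ell=\int_\Om v\cdot\na F_\ell$ and in \eqref{momentum}. Since $\ell^{1/4}+\ell^{-3}\ep^{3/8}\le2\ep^{1/40}$, both
\[
\Big[\int_O\zeta F(\cdot,0)\,dx\Big]_0^t-\int_0^t\!\!\int_\cB v\cdot\na F
\qquad\hbox{and}\qquad
\Big[\int_\cB v\cdot\na F\Big]_0^t+g\int_0^t\!\!\int_O\zeta f\,dx
\]
are $O(N^{3/2}\ep^{1+1/40})$, uniformly in the unit vector $(y_j)$. For $\lam_j\le N$ define
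\[
q_j(t)=\f1\ep\int_O\zeta e_j\,dx-\f i{\ep\omega_j}\int_\cB v\cdot\na\varphi_j.
\]
By duality,
\[
q_j(t)=q_j(0)+i\omega_j\int_0^tq_j+r_j(t),\qquad\Big(\sum|r_j(t)|^2\Big)^{1/2}\le CN^{3/2}\ep^{1/40}.
\]
Since $\omega_j\le C\sqrt N$, Duhamel's formula and Assumption \ref{reef assumption} give
\begin{equation}\label{modes}
\Big(\sum_{\lam_j\le N}|q_j(t)-c_je^{i\omega_jt}|^2\Big)^{1/2}\le C\big(\ep^\ga+N^2\ep^{1/40}\big).
\end{equation}

{\bf Step 3.} Conservation of energy. Consider $\cU_\ep=\ep^{-1}(\sqrt g\zeta,v)$ and $\cU=(\sqrt g\eta,\na\varphi)$ in $L^2\times L^2$. Both have constant norm. Let $\Pi$ be the orthogonal projection on the span of $(e_j,0)$ and $(0,\na\varphi_j)$ for $\lam_j\le N$. The left side of \eqref{modes} equals $g^{-1/2}\|\Pi(\cU_\ep-\cU)\|$, and $\|(1-\Pi)\cU\|\le CN^{-1/2}$. Hence
\[
\|\cU_\ep-\cU\|^2=\|\cU_\ep\|^2-\|\cU\|^2-2\langle\cU_\ep-\cU,\cU\rangle\le C\big(\ep^\ga+N^2\ep^{1/40}+N^{-1/2}\big).
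\]
It remains to take $N=\ep^{-1/100}$.
\end{proof}

\subsection{A weighted estimate on the bottom}\label{bottom}
We use a Rellich-type identity, in the spirit of \cite{AIT,AZ}.

\begin{lemma}\label{Rellich}
Let $\Theta(x,z)$ and $\p_z\Theta$ be Lipschitz. A graph solution satisfies
\begin{multline*}
\f d{dt}\int\Theta(x,\zeta)\psi\,dx+g\int\Theta(x,\zeta)\zeta\,dx+\f12\int\Theta(x,b)|v_b|^2dx\\
=\int_\Om\Big(\tfrac12|v|^2\p_z\Theta+w\,v\cdot\na\Theta+\Phi\,v\cdot\na\p_z\Theta\Big).
\end{multline*}
\end{lemma}

\begin{proof}
The field $wv-\f12|v|^2e_z$ is divergence free. Its outward flux per unit horizontal area is $\f12|v_b|^2$ on $\G_b$, and $w\dt\zeta-\f12|v|^2=\dt\psi+g\zeta$ on $\G_t$. Apply the divergence theorem to $\Theta\,(wv-\f12|v|^2e_z)+\Phi\,\p_z\Theta\,v$.
\end{proof}

In particular, for a smooth function $\chi(x)$,
\begin{equation}\label{psi eq}
\f d{dt}\int\chi\psi\,dx+g\int\chi\zeta\,dx+\f12\int\chi|v_b|^2dx=\int_\Om w\,u\cdot\na\chi.
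\end{equation}

We set
\[
\al=\ga'/3,\qquad O_\ep=\{H>\ep^2\},\qquad k(t,x)=\Big(\int_b^\zeta|v|^2dz\Big)^{1/2}.
\]
On $O_\ep$ one has $H^{-3\al}\le\ep^{-2\ga'}$, and also $H^{-3\al}\in L^3(O)$. So Proposition \ref{approx} and \eqref{L3} give
\begin{equation}\label{weighted energy}
\int_{O_\ep}H^{-3\al}(\zeta^2+k^2)\,dx\le C\ep^2.
\end{equation}
Near $\p O$ we use smooth coordinates $x=\Xi(y,r)$, with $y\in\p O$, $\Xi(y,0)=y$ and $H(\Xi(y,r))=r$.

\begin{proposition}\label{bottom estimate}
Let $m=(H-\ep^2)H^{-\al}$ on $O_\ep$, let $m=0$ elsewhere, and set $D(t)=\int m|v_b|^2dx$. Then
\[
\int_0^Tt^2(T-t)^2D(t)\,dt\le C\ep^2.
\]
\end{proposition}

\begin{proof}
{\bf Step 1.} The multiplier. Let $\vartheta$ be smooth, with $0\le\vartheta\le1$, $\vartheta(0)=1$ and $\vartheta=0$ on $[\f12,\infty)$. Set
\[
\Theta=m\,\vartheta\Big(\f{z-b}H\Big),\qquad J=\int\Theta(x,\zeta)\psi\,dx,\qquad B^2=\int_{O_\ep}H^{\al-1}\Phi_b^2\,dx.
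\]
In the fluid, $\Theta$ is supported in the layer $x\in\overline{O_\ep}$, $0\le z-b\le H/2$. There
\[
|\na\Theta|\le CH^{-\al},\qquad|\na\p_z\Theta|\le CH^{-1-\al},\qquad|\Phi|\le|\Phi_b|+H^{1/2}k.
\]
The integral of $|v|$ over a vertical segment of the layer is at most $H^{1/2}k$. By \eqref{weighted energy}, the right side in Lemma \ref{Rellich} is bounded by
\[
C\int_{O_\ep}\big(H^{-\al}k^2+H^{-\f12-\al}|\Phi_b|k\big)dx\le C\ep(\ep+B).
\]
If $\Theta(x,\zeta)\ne0$, then $\zeta<-H/2+A\ep^{3/4}$. So $H\le4|\zeta|$ or $H\le4A\ep^{3/4}$, and on $O_\ep$
\[
\Theta(x,\zeta)\le4H^{-\al}|\zeta|+H^{1-\al}1_{\{H\le4A\ep^{3/4}\}}.
\]
Since $\f34(\f32-\al)\ge1$, this gives $|\Theta(\cdot,\zeta)|_{L^2}\le C\ep$. At the same points $|\psi|\le|\Phi_b|+Ck$. We conclude that
\begin{equation}\label{J ineq}
|J|\le C\ep(\ep+B),\qquad J'+\tfrac12D\le C\ep(\ep+B).
\end{equation}

{\bf Step 2.} Estimate of $B$. Fix $\chi\in C_c^\infty(O)$ with $\chi\ge0$ and $\int\chi\,dx=1$. We add a constant to $\Phi$ so that $\int\chi\psi\,dx=0$ at $t=T/2$. Let
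\[
Z(t)=\Big|\int_{T/2}^tD\Big|.
\]
Since $\psi-\Phi_b=\int_b^\zeta w\,dz$, identity \eqref{psi eq} gives $|\int\chi\Phi_b\,dx|\le C(\ep+Z)$. Near $\p O$ we apply Hardy's inequality
\[
\int_0^as^{\al-1}F^2ds\le C\int_0^as^{1+\al}|F'|^2ds+C\int_{a/2}^aF^2ds
\]
in the variable $s=r-\ep^2$, with a fixed small $a$. In the interior of $O$ we apply Poincar\'e's inequality. As $s^{1+\al}\le Cm$, the result is
\begin{equation}\label{B ineq}
B\le C\big(\sqrt D+\ep+Z\big).
\end{equation}

{\bf Step 3.} Integration in time. Let $\rho=t^2(T-t)^2$ and $X=\int_0^T\rho D\,dt$. The function $\rho$ decreases away from $T/2$, so Fubini's theorem gives
\[
\int_0^T(\rho+|\rho'|)Z\,dt\le CX.
\]
Also $\rho+|\rho'|\le C\sqrt\rho$. We multiply the differential inequality in \eqref{J ineq} by $\rho$, integrate by parts and use \eqref{B ineq}. This yields
\[
X\le C\ep\big(\ep+\sqrt X+X\big).
\]
Since $X$ is finite, $X\le C\ep^2$ for small $\ep$.
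\end{proof}

\subsection{Proof of the breaking criterion}

\begin{proof}[Proof of Theorem \ref{breaking}]
Let $\theta$ be as in Definition \ref{trough}, and set $\bar\eta=\int\theta\eta\,dt$. Choose a smooth $\theta_1\ge0$ on $\p O$ with
\[
\int_{\p O}\theta_1=1,\qquad\int_{\p O}\theta_1\bar\eta<-\kappa.
\]
Suppose that a graph solution exists, and define
\[
G(t,r)=\int_{\p O}\theta_1(y)\,\Phi_b(t,\Xi(y,r))\,dy.
\]
Lemma \ref{Q lemma} and Assumption \ref{reef assumption} give
\begin{equation}\label{edge}
\dt G(t,2\ep^2)\le g\kappa\ep+C\ep^2.
\end{equation}
For $r\ge2\ep^2$ one has $m\ge\f12r^{1-\al}$. So the Cauchy--Schwarz inequality gives
\begin{equation}\label{osc}
|G(t,r)-G(t,2\ep^2)|\le Cr^{\al/2}\sqrt{D(t)}.
\end{equation}

Fix $\theta_2\in C_c^\infty(\f12,1)$ with $\theta_2\ge0$ and $\int\theta_2=1$. For small $R\ge4\ep^2$, define $\chi_R\in C_c^\infty(O)$ by
\[
\chi_R\,dx=R^{-1}\theta_2(r/R)\,\theta_1(y)\,dy\,dr.
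\]
Then $\int\chi_R\Phi_b\,dx$ is an average of $G(t,r)$ over $R/2<r<R$. By \eqref{edge}, \eqref{osc} and Proposition \ref{bottom estimate},
\[
-\int\theta'\!\int\chi_R\Phi_b\,dx\,dt\le g\kappa\ep+C\ep^2+CR^{\al/2}\ep.
\]
Since $\|\chi_R\|_{L^{3/2}(\cB)}\le CR^{1/3}$, Proposition \ref{approx} and \eqref{L3} give
\[
\Big|\int\chi_R(\psi-\Phi_b)\,dx\Big|=\Big|\int_\Om\chi_Rw\Big|\le CR^{1/3}\ep+C_R\ep^{1+\ga'}.
\]
Finally, \eqref{psi eq} and Propositions \ref{approx} and \ref{bottom estimate} give
\[
-\int\theta'\!\int\chi_R\psi\,dx\,dt\ge-g\ep\int\chi_R\bar\eta\,dx-C_R\ep^{1+\ga'}.
\]
Combining the three inequalities, we obtain
\[
-\int\chi_R\bar\eta\,dx\le\kappa+CR^{\al/2}+C_R\ep^{\ga'},
\]
where $C$ does not depend on $R$. As $R\to0$, the left side tends to $-\int_{\p O}\theta_1\bar\eta>\kappa$. Choosing first $R$ and then $\ep_0$ small, we reach a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary \ref{every}]
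We first show that no mode vanishes on the whole edge. Let $F$ be a real eigenfunction with eigenvalue $\lam>0$, and suppose that $f=F(\cdot,0)$ has zero trace on $\p O$. Let $Y=(x-x_0,z)$. Lemma \ref{JK} justifies the Rellich--Pohozaev identity
\[
\int_{\p\cB}\big(|\na F|^2\,Y\cdot n-2(Y\cdot\na F)\na_nF\big)=(d-1)\int_\cB|\na F|^2=(d-1)\lam|f|_{L^2}^2.
\]
The contribution of $z=-H$ is nonnegative by the assumption on $H$. That of $z=0$ is
\[
-2\lam\int_Of\,(x-x_0)\cdot\na f\,dx=d\lam|f|_{L^2}^2.
\]
Hence $f=0$.

Now let $\eta\ne0$, and choose $\lam$ such that $\sum_{\lam_j=\lam}c_je_j\ne0$. This function has a nonzero trace on $\p O$, so its integral against some smooth $\theta_1\ge0$ is nonzero. Choose $\theta\in C_c^\infty(0,1)$ with $\theta\ge0$, $\int\theta=1$ and $\int\theta(t)e^{i\sqrt{g\lam}\,t}dt\ne0$. Consider
\[
a(s)=\int_{\p O}\theta_1\Big(\int\theta(t-s)\eta(t)\,dt\Big)dy.
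\]
By Lemma \ref{JK}, $a$ is a uniform limit of trigonometric polynomials without constant term. So it is almost periodic with mean zero, and its coefficient at the frequency $\sqrt{g\lam}$ is nonzero. If $a$ were nonnegative on $(0,\infty)$, this coefficient would be bounded by the mean. Thus $a(s)<0$ for some $s>0$, and Definition \ref{trough} holds with $T=s+1$ and a small $\kappa>0$.
\end{proof}

\section{Fixed contact points}\label{contact}

We return to the configuration of \cite{Ming}. Let $d=1$ and $g\ge0$. The bottom $\G_b$ is the graph of $b\in C^1([x_l,x_r])$, with end points $p_l$, $p_r$, and we normalize $b(x_l)=0$.

\begin{assumption}\label{contact assumption}
The surface $\G_t$ is a simple $C^1$ arc from $p_l$ to $p_r$ which does not meet $\G_b$ elsewhere. The enclosed domain $\Om$ lies on the upper side of $\G_b$, stays above a fixed horizontal line, and is transported by $v$. The functions $v$, $P$ are $C^1$ in $(t,x,z)$ up to the boundary, satisfy \eqref{Bernoulli}--\eqref{bc}, and $v=0$ at $p_l$ and $p_r$.
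\end{assumption}

The contact angles are arbitrary and may vary in time, and the surface may overturn. In \cite{Ming} one has $g=0$, and $v$ vanishes at the corners faster than linearly.

By \eqref{Bernoulli}, $\Phi(t,p_l)$ is constant, and we take it to be zero. We define
\[
M_0=|\Om|+\int b\,dx,\qquad W=\int_\Om w,\qquad Y=-\int\Phi_b\,dx-W.
\]
For a graph, $M_0=\int\zeta\,dx$ is the excess volume and $Y=-\int\psi\,dx$.

\begin{theorem}\label{fixed}
Let Assumption \ref{contact assumption} hold, and let $gM_0\ge0$.

(1) If the solution exists for all $t\ge0$, then $gM_0=0$, $\Phi(0,p_r)=\Phi(0,p_l)$, and either $Y(0)<0$ or $v\equiv0$.

(2) If the solution exists for all $t\in\RR$, then $v\equiv0$.
\end{theorem}

\begin{proof}
The proof of \eqref{id4} applies, since the wetted part of the bottom is fixed. As $\Phi_b(t,x_l)=0$, we have $|\Phi_b|_{L^\infty}\le C|v_b|_{L^2}$. Therefore
\[
Y'=\tfrac12|v_b|_{L^2}^2+gM_0\ge c\,(Y+W)^2.
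\]
The height $z$ is bounded below, so conservation of energy gives $W_*=\sup|W|<\infty$.

Assume that the solution exists for all $t\ge0$. If $Y>W_*$ at some time, then $y=Y-W_*$ satisfies $y'\ge cy^2$ from that time on, and it blows up. So $Y$ is nondecreasing and bounded above. It follows that
\[
gM_0=0,\qquad\int_0^\infty|v_b|_{L^2}^2\,dt<\infty.
\]
By \eqref{Bernoulli}, $\Phi(t,p_r)=\Phi(0,p_r)-gb(x_r)t$. This function of $t$ is square integrable, so it vanishes.

The function $Y+W$ is also square integrable, so $t^{-1}\int_0^t(Y+W)\to0$. Since $W=\f d{dt}\int_\Om z$, the integral $\int_0^tW$ is bounded below. Hence $\lim_{t\to\infty}Y\le0$, that is
\[
Y(0)\le-\f12\int_0^\infty|v_b|_{L^2}^2\,dt.
\]
If $Y(0)\ge0$, then $v_b\equiv0$. The holomorphic function $u-iw$ then vanishes on a boundary arc, so $v\equiv0$. This proves (1).

Reversing time changes the sign of $v$ and of $Y$. If the solution exists on $\RR$, we apply (1) in both directions. We obtain $Y(0)=0$, and then $v\equiv0$.
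\end{proof}

\end{document}
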